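# K-stability of smooth Fano hypersurfaces of at least logarithmic degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every smooth Fano hypersurface $X\subset\mathbb P^{n+1}$ of degree $d\ge5$ with $n\le e^{d-1}/(d-1)$ is K-stable, and so admits a Kähler–Einstein metric. For $d\ge 6$ the previously known range was $n\le 2d$. We also prove that every smooth Fano hypersurface of dimension $n$ has stability threshold at least $(n+1)/(n+2)$.

## 1. Introduction

Let $X\subset\mathbb P^{n+1}_{\mathbb C}$ be a smooth hypersurface of degree $d$, with $3\le d\le n+1$. It is a Fano manifold of index $r=n+2-d$. A well-known conjecture says that every such $X$ is K-stable, or equivalently Kähler–Einstein; see [AZ23] and [XZ, Problem 6].

### Previous results

The conjecture is known in the following cases.

* Index $r=1$ (Fujita [Fu]), index $r=2$ (Abban–Zhuang [AZ22]), and $r\ge3$ with $n\ge r^3$ (Abban–Zhuang [AZ23]).
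* Cubics of dimension $2$, $3$ and $4$ ([T90], [LX19], [Liu]). Cubics of all dimensions are treated in 2026 manuscripts of Kong–Shen–Zhao–Zhao and of Pan–Wu; see [LX26, §1.3].
* All quartics, quintics with $n\le 11$, and degrees $d\ge6$ with $n\le2d$, in the recent preprint of K. Liu and H. Xu [LX26].

Thus about half of the degrees remained open in each large dimension.

### New results

Let $\delta(X)$ be the stability threshold of $(X,-K_X)$. All logarithms are natural. Put
$$\varepsilon(n,d)=d-1-\log(d-1)-\sum_{j=1}^{\lfloor (n+2)/2\rfloor}\frac1j .$$

**Theorem A.** *Let $X$ be as above. Suppose $\varepsilon(n,d)>0$, and put $\varepsilon=\min\{1,\varepsilon(n,d)\}$. Then*
$$\delta(X)\ \ge\ \frac{(n+1)(r+\varepsilon)}{r\,(n+1+\varepsilon)}\ >\ 1 .$$
*In particular, $X$ is uniformly K-stable and admits a Kähler–Einstein metric whenever*
$$d\ge5\qquad\text{and}\qquad n\le \frac{e^{d-1}}{d-1}.$$
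*These two conditions hold if $d\ge\max\{5,\ \log n+\log\log n+2\}$.*

| degree $d$ | 5 | 6 | 7 | 8 | 10 |
|---|---|---|---|---|---|
| previously known for $n\le$ | 11 | 12 | 14 | 16 | 20 |
| proved here for $n\le$ | 13 | 29 | 67 | 156 | 900 |

In these cases the link of the affine cone over $X$ is a Sasaki–Einstein manifold.

**Theorem B.** *For every $X$ as above, $\delta(X)\ge\frac{n+1}{n+2}$.*

Theorem A settles the conjecture for all but $O(\log n)$ degrees in dimension $n$. Together with the cited results on cubics and quartics, which our proofs do not use, it gives the conjecture in all dimensions $n\le13$ and for all indices $r\le10$.

We do not prove the full conjecture. The cases that remain satisfy $5\le d<\log n+\log\log n+2$, and for them we obtain only Theorem B.

### Method

One step of our proof parallels the idea of Boyer and Nakamaye [BN, §2], who build on Johnson and Kollár [JK]. There one passes to the affine cone and cuts successively with hypersurfaces that meet properly. Bézout's theorem then bounds a multiplicity, and this gives the log canonical estimate needed for an Einstein metric.

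They apply this to anticanonical $\mathbb Q$-divisors, which works only when the index is small. We apply a Bézout bound instead to an auxiliary ideal $I$, generated in degree $d-1$, that any destabilizing valuation produces (§3). The smoothness of $X$ forces many generators of $I$ to have independent differentials (§4). Cutting with these generators first improves the Bézout estimate (§5). An argument on the affine cone lets us use that estimate along centres of every relevant dimension (§6).

Several ideas are borrowed. Bases compatible with two filtrations come from [AZ22]. Estimating a valuation through the threshold of an associated multiplier ideal appears in [Zh]. Lemma 4.1 is a geometric form of the generalized principal ideal theorem [EE]. The inequality $A\ge N-k_0$ in §7 is a form of a bound in [dFEM].

## 2. Conventions and quoted results

Throughout, $N=n+2$ and $q=d-1$, so $r=n+1-q$. Let $f\in\mathbb C[x_1,\dots,x_N]$ define $X$. Let $R$ be the homogeneous coordinate ring of $X$, and $H$ the hyperplane class.

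A *divisorial valuation* is a positive rational multiple of $\operatorname{ord}_F$, for a prime divisor $F$ over a given smooth variety. We write $A(\cdot)$ for its log discrepancy on that variety. For a valuation on a projective variety, the value of a form is the value of a local equation at the centre. We write $\mathcal J$ for multiplier ideals.

**(Q1) The stability threshold** ([FO], [BJ]). Let $v$ be a divisorial valuation on $X$. Let $(s_i)$ be a basis of $R_m$ compatible with the filtration defined by $v$. The numbers
$$S_m(v)=\frac{1}{m\dim R_m}\sum_i v(s_i)$$
converge to a limit $S(v)$, and $\delta(X)=\inf_v A(v)/(rS(v))$. If $\delta(X)>1$, then $X$ is uniformly K-stable. It is then Kähler–Einstein by [CDS], [T15].

**(Q2) Multiplier ideals** ([La, Ch. 9], [La2]). Let $Y$ be smooth and projective, and let $\Delta\ge0$ be a $\mathbb Q$-divisor.

* If $g$ is a local section of $\mathcal J(\mathfrak a^c)$, then $v(g)>c\,v(\mathfrak a)-A(v)$ for divisorial $v$.
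* (Nadel vanishing.) If $L$ is Cartier and $L-K_Y-\Delta$ is ample, then $H^1(Y,\mathcal J(\Delta)(L))=0$.
* Let $D\not\subset\operatorname{Supp}\Delta$ be a smooth prime divisor. There is an ideal $\mathcal A$ and an exact sequence
$$0\to\mathcal J(\Delta)(-D)\to\mathcal A\to\mathcal J(D,\Delta|_D)\to0,$$
such that $\mathcal A\subset\mathcal J(\Delta+tD)$ for all $0\le t<1$.

**(Q3) Log canonical thresholds** ([La, §9.5], [DK]). The threshold of an ideal at a point does not increase on restriction to a smooth subvariety through the point. It is lower semicontinuous in families. For a sum of ideals in disjoint sets of variables, it is the sum of the thresholds.

**(Q4) The Demailly–Pham inequality** ([DP]). Let $\mathfrak q$ be an ideal primary to the maximal ideal of a smooth $m$-dimensional germ. Let $\mu_i$ be the multiplicity of its restriction to a general $i$-dimensional linear section, with $\mu_0=1$. Then
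$$\operatorname{lct}(\mathfrak q)\ge\sum_{i=1}^m\frac{\mu_{i-1}}{\mu_i}.$$

**(Q5) Finite generation** ([BCHM, Corollaries 1.4.3 and 1.3.2]). An exceptional divisor of log discrepancy less than $1$ over a klt pair can be extracted as the only exceptional divisor of a projective $\mathbb Q$-factorial model. A $\mathbb Q$-factorial variety of Fano type is a Mori dream space.

## 3. A destabilizing valuation decomposes the equation

**Proposition 3.1.** *Let $v=\operatorname{ord}_F$ be a divisorial valuation on $X$, and put*
$$E=(n+1)S(v)-A(v).$$
*There are forms $g_1,\dots,g_N$ of degree $q$ such that*
$$f=\sum_{i=1}^N x_ig_i\qquad\text{and}\qquad v(g_i|_X)\ge E\ \text{ for all } i.$$

*Proof.* Since $v$ is integer valued, it suffices to obtain $v(g_i|_X)>E-\eta$ for an arbitrary fixed $\eta>0$.

A *flag* will mean a sequence of linear forms $\ell_1,\dots,\ell_n$ such that each $X_j=X\cap\{\ell_1=\dots=\ell_j=0\}$ is smooth of dimension $n-j$. By Bertini's theorem, every partial flag extends to a flag. Put $R^{(j)}=R/(\ell_1,\dots,\ell_j)$. This ring is a domain for $j\le n-1$.

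**Step 1: a section with prescribed orders along a flag.** For a nonzero form $h\in R$, let $\nu_1(h)$ be the largest exponent such that $\ell_1^{\nu_1(h)}$ divides $h$. Divide by this power, restrict to $X_1$, and repeat with $\ell_2$, and so on. This defines $\nu(h)\in\mathbb N^n$. On products, $\nu_1,\dots,\nu_{n-1}$ are additive and $\nu_n$ is superadditive.

The lexicographic order on $\nu$ filters $R_m$. Its graded piece at $\alpha\in\mathbb N^n$, for $|\alpha|\le m$, is $R^{(n)}_{m-|\alpha|}$. This space has dimension $\min\{m-|\alpha|+1,d\}$.

Choose a basis of $R_m$ compatible with both this filtration and the filtration by $v$. Let $\Phi_m$ be the product of its elements. It has degree $M_m=m\dim R_m$, and
$$v(\Phi_m)=M_mS_m(v),\qquad \nu_j(\Phi_m)=a_m\ \ (j<n),\qquad \nu_n(\Phi_m)\ge a_m,$$
where
$$a_m=\sum_{|\alpha|\le m}\alpha_1\min\{m-|\alpha|+1,d\}.$$
The number $a_m$ does not depend on the flag. Computing the barycentre of a simplex gives $a_m/M_m\to1/(n+1)$.

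Multiply $\Phi_m$ by $(\ell_1\cdots\ell_n)^b$, where $b=\lceil\theta a_m\rceil$ and $\theta>0$. Put
$$M=M_m+nb,\qquad a=a_m+b,\qquad \lambda=M_mS_m(v).$$
As $m\to\infty$,
$$\frac Ma\to\frac{n+1+n\theta}{1+\theta}<n+1,\qquad \frac\lambda a\to\frac{(n+1)S(v)}{1+\theta}.$$
Take $\theta$ small and then $m$ large. We obtain numbers $M,a,\lambda$ and a rational $c>0$, all **independent of the flag**, such that
$$M<(n+1)a,\qquad ca<1,\qquad c\lambda>(n+1)S(v)-\eta. \tag{1}$$
For every flag, the space
$$V_0=\{h\in R_M: v(h)\ge\lambda\}$$
contains a nonzero $\Phi$ with $\nu_j(\Phi)=a$ for $j<n$ and $\nu_n(\Phi)\ge a$.

**Step 2: choice of the flag.** Define successively
$$V_j'=\{h\in R^{(j)}:\ell_{j+1}^a h\in V_j\},\qquad V_{j+1}=V_j'|_{X_{j+1}}.$$
The space $V_j$ depends only on $\ell_1,\dots,\ell_j$. By Step 1, $V_j$ and $V_j'$ are nonzero for $j\le n-1$, whatever the flag. The forms in $V_j'$ have degree $M-(j+1)a$, and (1) gives
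$$c\,\bigl(M-(j+1)a\bigr)<n-j. \tag{2}$$

Put $\mathcal J_j=\mathcal J(X_j,c\,|V_j|)$. We choose the flag inductively. Given $\ell_1,\dots,\ell_j$, take $\ell_{j+1}$ general, so that it is a nonzerodivisor on $\mathcal O_{X_j}/\mathcal J_j$. At the last step we also require that $\ell_n$ vanish at no base point of $V_{n-1}$.

Let $P^{(j)}=\mathbb C[x_1,\dots,x_N]/(\ell_1,\dots,\ell_j)$. Since $q<d$, we have $P^{(j)}_q=H^0(X_j,\mathcal O(q))$ for $j\le n-1$. Put $W_j=H^0(X_j,\mathcal J_j(q))\subset P^{(j)}_q$. We prove by descending induction that
$$f\in P^{(j)}_1\cdot W_j\quad\text{in }P^{(j)}. \tag{3}$$

**Step 3: the plane curve.** On $X_{n-1}$ we have $\mathcal J_{n-1}=\mathcal O(-\Theta)$, where $\Theta=\lfloor cB\rfloor$ and $B$ is the base divisor of $V_{n-1}$. The divisor $B$ is disjoint from $\{\ell_n=0\}$. Hence $B\le\operatorname{div}h$ for any nonzero $h\in V'_{n-1}$. By (2), $\deg\Theta<d$.

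So $\Theta$ is a subscheme of $\mathbb P^2$ of length at most $q$. It imposes independent conditions on forms of degree $q-1$. Its ideal is therefore $q$-regular, and is generated in degrees at most $q$. This ideal contains the equation of the curve, which has degree $q+1$. This proves (3) for $j=n-1$.

**Step 4: lifting.** Let $j\le n-2$ and $D=X_{j+1}$. Let $\Delta$ be $c$ times the average of many general members of $|V_j'|$. Then $D\not\subset\operatorname{Supp}\Delta$ and $\mathcal J(D,\Delta|_D)=\mathcal J_{j+1}$.

The divisor $\Delta+caD$ is $c$ times an average of members of $|V_j|$. Since $ca<1$, the ideal $\mathcal A$ of (Q2) satisfies
$$\mathcal A\subset\mathcal J(\Delta+caD)\subset\mathcal J_j.$$
We have $(q-1)H-K_{X_j}=(n-j)H$. By (2) and Nadel vanishing, $H^1(X_j,\mathcal J(\Delta)(q-1))=0$. The exact sequence in (Q2) now shows that every element of $W_{j+1}$ lifts to $W_j$.

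Lift the expression (3) for $j+1$. We obtain, in $P^{(j)}$,
$$f=\sum_i x_ig_i+\ell_{j+1}h,\qquad g_i\in W_j,\quad h\in P^{(j)}_q.$$
On $X_j$ this says that $\ell_{j+1}h$ is a section of $\mathcal J_j(d)$. As $\ell_{j+1}$ is a nonzerodivisor modulo $\mathcal J_j$, we get $h\in W_j$. This proves (3) for $j$.

Finally, every $g\in W_0$ satisfies $v(g)>c\lambda-A(v)>E-\eta$. ∎

## 4. The auxiliary ideal

In §§4–6 we fix an expression $f=\sum x_ig_i$ with $\deg g_i=q$. We put $I=(g_1,\dots,g_N)$ and assume that $I$ has a zero in $\mathbb P^{N-1}$. Our goal is the following estimate, whose proof is completed in §7.

**Theorem C.** *Let $\gamma=\operatorname{lct}(\mathbb P^{N-1},I)$.*

1. *We have $\gamma\ge N/d$.*
2. *If $\varepsilon(n,d)>0$, then $q\gamma\ge N-1+\min\{1,\varepsilon(n,d)\}$.*

The smoothness of $X$ enters through the next lemma.

**Lemma 4.1.** *Let $Z\subset\mathbb P^{N-1}$ be an irreducible variety of dimension $k-1$ on which $I$ vanishes. Let $\rho$ be the rank of the matrix $(\partial_jg_i)$ at a general point of $Z$. Then $k\le\rho\le N-k$. In particular, $k\le\lfloor N/2\rfloor$.*

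*Proof.* The differentials $dg_i$ annihilate the tangent space of the affine cone over $Z$. Hence $\rho\le N-k$.

Consider the map $\mathcal O_Z^N\to\mathcal O_Z(q-1)^N$ that sends the $i$-th basis vector to $\nabla g_i$. Its kernel defines a rational map from $Z$ to a Grassmannian. Resolve this map by a smooth projective model $\widetilde Z\to Z$. On $\widetilde Z$ the original map factors as
$$\mathcal O^N\twoheadrightarrow\mathcal C\to\mathcal O(q-1)^N,$$
where $\mathcal C$ is a globally generated vector bundle of rank $\rho$.

The section $(x_1,\dots,x_N)$ of $\mathcal O(1)^N$ maps to $\sum x_i\nabla g_i$. On $Z$ this equals $\nabla f$, which vanishes nowhere. So $\mathcal C(1)$ has a nowhere vanishing section. Hence $\rho\ge1$ and $c_\rho(\mathcal C(1))=0$.

Suppose $\rho\le k-1$. The Chern classes of a globally generated bundle are represented by effective cycles, so
$$0=c_\rho(\mathcal C(1))\cdot H^{k-1-\rho}=\sum_{i=0}^\rho c_i(\mathcal C)\cdot H^{k-1-i}\ \ge\ \deg Z>0.$$
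This is a contradiction. ∎

## 5. The Bézout estimate

**Lemma 5.1.** *Let $u$ be a divisorial valuation on $\mathbb P^{N-1}$ whose centre $Z$ has dimension $k-1$. Suppose $u(I)\ge qb$ for a rational $b>0$. Then*
$$A(u)\ge kqb. \tag{4}$$
*Put $m=N-2k\ge0$. Suppose also that there are rational numbers $b\ge c_1\ge\dots\ge c_m>0$ with the following property: for each $i$, the common zero set in $\mathbb C^N$ of the forms $h$ of positive degree with $u(h)\ge c_i\deg h$ has dimension at most $N-k-i$. Then*
$$A(u)\ \ge\ k(q-\log q)\,b+\sum_{i=1}^m c_i. \tag{5}$$

*Proof.* By Lemma 4.1 we may renumber so that $g_1,\dots,g_k$ have independent differentials at a general point of $Z$. Their divisors have simple normal crossings there, so $A(u)\ge\sum_{i\le k}u(g_i)$. This proves (4). It also proves (5) if $m=0$, so assume $m>0$.

Raising finitely many forms to a common degree $D$, we obtain linear systems $U_1,\dots,U_m$ of degree $D$ such that
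$$u(U_i)\ge c_iD,\qquad \dim\operatorname{Bs}(U_i)\le N-k-i-1.$$
Let $\Pi\subset\mathbb P^{N-1}$ be a general linear subspace of codimension $k-1$, and let $o\in Z\cap\Pi$. Then $\Pi$ is transverse to $Z$ at $o$, and $\dim(\operatorname{Bs}(U_i)\cap\Pi)\le m-i$.

The differentials of $g_1,\dots,g_k$ vanish on $T_oZ$, so they remain independent on $\Pi$. Hence the germ
$$T=\Pi\cap\{g_1=\dots=g_k=0\}$$
at $o$ is smooth of dimension $m$. Choose general $F_i\in U_i$ successively. They vanish at $o$. By the bounds on the base loci, $F_1,\dots,F_i$ cut $T$ in dimension $m-i$.

Let $L$ be sufficiently divisible. Put $a=L/(qb)$ and $n_i=L/(c_iD)$. The ideal
$$\mathfrak c=(g_1^a,\dots,g_k^a,F_1^{n_1},\dots,F_m^{n_m})$$
has $u(\mathfrak c)\ge L$. By (Q3),
$$A(u)\ge L\operatorname{lct}_o(\mathfrak c)\ge L\operatorname{lct}_o(\mathfrak c|_\Pi).$$

Take local analytic coordinates $(g,z)$ on $\Pi$, with $g=(g_1,\dots,g_k)$. Replace each $F_i(g,z)$ by $F_i(tg,z)$. For $t\ne0$ this gives an ideal isomorphic to $\mathfrak c|_\Pi$. Letting $t\to0$ and using (Q3), we get
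$$A(u)\ge kqb+L\operatorname{lct}_o(T,\mathfrak q),\qquad \mathfrak q=(F_1^{n_1},\dots,F_m^{n_m})|_T. \tag{6}$$

We now bound the multiplicities $\mu_i$ of $\mathfrak q$. In $\Pi\cong\mathbb P^{k+m}$, the point $o$ is an isolated common zero of $g_1,\dots,g_k$, of $F_1,\dots,F_i$, and of $m-i$ general linear forms through $o$. By Bézout's theorem for isolated solutions [Ful, §12.3], the intersection multiplicity at $o$ is at most $q^kD^i$. Therefore
$$\mu_i\le n_1\cdots n_i\,q^kD^i=\frac{q^kL^i}{c_1\cdots c_i}.$$

Put $t_i=L\mu_{i-1}/\mu_i$. The last inequality says that
$$\sum_{j\le i}\log\frac{t_j}{c_j}\ge-k\log q\qquad(1\le i\le m).$$
Use (Q4), the inequality $t\ge c+c\log(t/c)$, and summation by parts with $c_{m+1}=0$:
$$L\operatorname{lct}_o(T,\mathfrak q)\ \ge\ \sum_i t_i\ \ge\ \sum_i c_i+\sum_i(c_i-c_{i+1})\sum_{j\le i}\log\frac{t_j}{c_j}\ \ge\ \sum_i c_i-c_1k\log q.$$
Since $c_1\le b$, this and (6) give (5). ∎

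## 6. Enlarging the centre on the affine cone

Theorem C is clear if $q\gamma\ge N$, so assume $q\gamma<N$. Let $w$ be a divisorial valuation on $\mathbb P^{N-1}$ that computes $\gamma$. Normalize it so that
$$w(I)=q,\qquad A(w)=q\gamma.$$

**Lemma 6.1.** *There are finitely many nonzero forms $h_\alpha$ of positive degree such that every form $h$ is a linear combination of monomials in the $h_\alpha$, each of degree $\deg h$ and of $w$-value at least $w(h)$.*

*Proof.* Write $w$ as a multiple of $\operatorname{ord}_F$. By Lemma 4.1, $F$ is exceptional. Let $\Delta$ be $\gamma$ times the average of many general members of $|I_q|$. Then $(\mathbb P^{N-1},\Delta)$ is log canonical, $F$ has log discrepancy $0$, and $-(K+\Delta)$ is ample.

For small $\eta>0$, the pair with boundary $(1-\eta)\Delta$ is klt, and $F$ has log discrepancy less than $1$. Extract $F$ on a model $Y$ by (Q5). The crepant boundary $\Delta_Y$ is effective and klt, and $-(K_Y+\Delta_Y)$ is nef and big. So $Y$ is of Fano type. Hence the ring $\bigoplus_{m,j\ge0}H^0(Y,mH-jF)$ is finitely generated. Take the $h_\alpha$ to be bihomogeneous generators. ∎

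For $0\le s<1$ define
$$Z_s=\{z\in\mathbb C^N: h_\alpha(z)=0\text{ whenever }w(h_\alpha)>s\deg h_\alpha\},\qquad \kappa(s)=\dim Z_s.$$
The function $\kappa$ is a nondecreasing, right-continuous step function with rational jump points.

By Lemma 6.1, every form $h$ with $w(h)>s\deg h$ vanishes on $Z_s$. In particular, $I$ vanishes on $Z_s$. Also, $Z_s$ contains the cone over the centre of $w$. By Lemma 4.1,
$$1\le\kappa(s)\le\lfloor N/2\rfloor. \tag{7}$$

**Proposition 6.2.** *For every rational $s\in(0,1)$ there is a divisorial valuation $u$ on $\mathbb P^{N-1}$ such that:*

1. *the centre of $u$ has dimension $\kappa(s)-1$;*
2. *$u(h)\ge w(h)-s\deg h$ for every form $h$;*
3. $\displaystyle A(w)\ \ge\ A(u)+Ns-\int_0^s\kappa(\sigma)\,d\sigma.$

*Proof.* We work with divisorial valuations $p$ on $\mathbb C^N$ centred at the origin. Let $\mathfrak m$ be the ideal of the origin. We need two elementary facts.

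**(a) Jacobians.** Let $y_1,\dots,y_N\in\mathfrak m$ have Jacobian determinant $J\neq0$. The form $d\log y_1\wedge\dots\wedge d\log y_N$ has at most a simple pole along any divisor. Hence
$$A(p)\ \ge\ \sum_i p(y_i)-p(J). \tag{8}$$
Now let $y_1,\dots,y_N\in\mathfrak m$ have powers $y_i^{n_i}$ of equal $p$-value, such that the $N-1$ ratios $y_i^{n_i}/y_1^{n_1}$ are algebraically independent in the residue field of $p$. Then the form has nonzero residue. So $J\ne0$, and equality holds in (8).

**(b) Passing to projective space.** If $p$ restricts to a nontrivial valuation $u$ of $\mathbb C(\mathbb P^{N-1})$, then $u$ is divisorial and
$$A(p)\ \ge\ N\,p(\mathfrak m)+A(u). \tag{9}$$

To see the inequality, write $u=c\operatorname{ord}_G$ with $G$ on a smooth model $Y\to\mathbb P^{N-1}$. The blow-up of the origin in $\mathbb C^N$ is a line bundle over $\mathbb P^{N-1}$. Pull it back to $Y$. Let $G_0$ be the zero section and $G_1$ the preimage of $G$. Over the generic point of $G$, the divisor $G_0+G_1$ has simple normal crossings. The difference of the two sides of (9) is the log discrepancy of $p$ for this boundary, so it is nonnegative.

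Equality holds in (9) for the monomial valuation with weights $(1,c)$ along $(G_0,G_1)$. Applying this construction to $w$ gives a divisorial valuation $\widetilde w$ with
$$\widetilde w(h)=w(h)+\deg h\ \text{ for forms } h,\qquad A(\widetilde w)=A(w)+N.$$

**Step 1: a family of Rees valuations.** Consider the list consisting of all the $h_\alpha$ and all the $x_i$. For rational $t\in[0,1)$, give its entries the weights
$$\omega_t(h_\alpha)=w(h_\alpha)+\deg h_\alpha,\qquad \omega_t(x_i)=1+t.$$
For $t>0$ choose a sufficiently divisible integer $L_t$. Let $\mathfrak b_t$ be the $\mathfrak m$-primary ideal generated by the powers $y^{L_t/\omega_t(y)}$ of the entries $y$.

Let $\mathcal R_t$ be the finite set of Rees valuations of $\mathfrak b_t$, normalized by $p(\mathfrak b_t)=L_t$. These are the valuations of the exceptional prime divisors on the normalized blow-up $B_t$ of $\mathfrak b_t$. Put $\mathcal R_0=\{\widetilde w\}$.

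Every $p\in\mathcal R_t$ satisfies $p(y)\ge\omega_t(y)$ for all entries $y$. By Lemma 6.1,
$$p(h)\ge w(h)+\deg h\quad\text{for every form }h. \tag{10}$$
Moreover, if $t'<t$ and $p\in\mathcal R_t$, then every form $h$ satisfies
$$p(h)\ \ge\ \min_{p'\in\mathcal R_{t'}}p'(h). \tag{11}$$
For $t'=0$ this is (10). For $t'>0$, we have $p(\mathfrak b_{t'})\ge L_{t'}$. Then (11) follows because the Rees valuations of an ideal determine the integral closures of all its powers.

Call $p\in\mathcal R_t$ *tight* if $p(\mathfrak m)=1+t$. For such $p$, choose $x_i$ of value $1+t$. Then (10) gives
$$p\bigl(h/x_i^{\deg h}\bigr)\ge w(h)-t\deg h. \tag{12}$$
So the centre of a tight $p$ on $\mathbb P^{N-1}$ lies in $\mathbb P(Z_t)$.

**Step 2: growth of log discrepancies.** Put $\Lambda(t)=\max_{p\in\mathcal R_t}A(p)$. We claim that
$$\Lambda(t)\le\Lambda(t')+\kappa(t)(t-t')\qquad(t'<t). \tag{13}$$

Let $p\in\mathcal R_t$. The generators of $\mathfrak b_t$ map the divisor of $p$ finitely to a projective space. So there are $N$ entries $y_1,\dots,y_N$, with $p(y_i)=\omega_t(y_i)$, to which the equality case of (a) applies. Let $J$ be their Jacobian, which is a nonzero form.

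Suppose $j$ of these entries come from the part $x_1,\dots,x_N$ of the list. If $j\ge1$, then $p$ is tight, and $j-1$ ratios of coordinates are algebraically independent on its centre in $\mathbb P^{N-1}$. This centre lies in $\mathbb P(Z_t)$. So in all cases $j\le\kappa(t)$.

By (11) there is $p'\in\mathcal R_{t'}$ with $p'(J)\le p(J)$. Applying (8) to $p'$ gives
$$A(p')\ \ge\ \sum_i\omega_{t'}(y_i)-p(J)\ =\ A(p)-j(t-t').$$
This proves (13). Summing (13) over increasingly fine rational partitions of $[0,s]$, we obtain
$$\Lambda(s)\le A(w)+N+\int_0^s\kappa(\sigma)\,d\sigma. \tag{14}$$

**Step 3: a valuation with the required centre.** Let $0\ne z\in Z_s$, and choose $i$ with $z_i\ne0$. Consider the line $\tau\mapsto\tau z$. Each $h_\alpha$ either vanishes identically on this line or satisfies $w(h_\alpha)\le s\deg h_\alpha$. So every generator of $\mathfrak b_s$ has order at least $L_s/(1+s)$ at $\tau=0$. The generator $x_i^{L_s/(1+s)}$ has exactly this order.

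The line lifts to $B_s$ and meets the exceptional locus at a point $\xi$. By the preceding paragraph, $x_i^{L_s/(1+s)}$ generates the invertible ideal $\mathfrak b_s\mathcal O_{B_s}$ at $\xi$. By normality, all the ratios $x_j/x_i$ are regular at $\xi$, and their values there are $z_j/z_i$.

The point $\xi$ lies on an exceptional prime divisor. The corresponding element of $\mathcal R_s$ is tight, and its centre on $\mathbb P^{N-1}$ contains $[z]$.

Thus $\mathbb P(Z_s)$ is the union of the centres of the finitely many tight elements of $\mathcal R_s$. Choose a tight $p$ whose centre has dimension $\kappa(s)-1$. Let $u$ be its restriction to $\mathbb C(\mathbb P^{N-1})$. It is nontrivial by (7), and it satisfies assertion 1. Assertion 2 is (12). Finally, (9) and (14) give
$$N(1+s)+A(u)\ \le\ A(w)+N+\int_0^s\kappa(\sigma)\,d\sigma,$$
which is assertion 3. ∎

## 7. Proofs of the theorems

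### Proof of Theorem C

Keep the notation of §6, and write $A=A(w)=q\gamma$. For rational $s\in(0,1)$, let $u$ be given by Proposition 6.2. Then $u(I)\ge q(1-s)$.

**Part 1.** Let $k_0=\kappa(0)$, and take $s$ so small that $\kappa(s)=k_0$. Proposition 6.2 gives
$$A\ge A(u)+(N-k_0)s.$$
By the definition of $\gamma$, we have $A(u)\ge\gamma\, u(I)\ge(1-s)A$. Hence $A\ge N-k_0$. By (4), we also have $A(u)\ge k_0q(1-s)$. Letting $s\to0$ gives $A\ge qk_0$.

Together these give $(q+1)A\ge qN$, that is, $\gamma\ge N/d$.

**Part 2.** Put $k=\kappa(s)$ and $m=N-2k$. For $1\le i\le m$ define
$$c_i=\sup\{\sigma-s:\ s\le\sigma<1,\ \kappa(\sigma)\le N-k-i\}.$$
These numbers are rational. Since $\kappa$ is right-continuous, $1-s\ge c_1\ge\dots\ge c_m>0$. By (7), we have $0\le N-k-\kappa(\sigma)\le m$ for $s\le\sigma<1$. Therefore
$$\sum_i c_i=\int_s^1\bigl(N-k-\kappa(\sigma)\bigr)\,d\sigma.$$

Take $\sigma$ slightly less than $s+c_i$. The set $Z_\sigma$ has dimension at most $N-k-i$. It is cut out by those $h_\alpha$ with $w(h_\alpha)\ge(s+c_i)\deg h_\alpha$, and these satisfy $u(h_\alpha)\ge c_i\deg h_\alpha$. So Lemma 5.1 applies with $b=1-s$.

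Combining (5) with Proposition 6.2, we find that for every rational $s\in(0,1)$,
$$A\ \ge\ N-\int_0^1\kappa(\sigma)\,d\sigma+(q-1-\log q)\,\kappa(s)(1-s). \tag{15}$$

Let $\beta$ be the supremum of $\kappa(s)(1-s)$ over these $s$. By (7), $\beta\ge1$. The interval $\{\sigma\in[0,1):\kappa(\sigma)\ge j\}$ has length at most $\min\{1,\beta/j\}$, and it is empty for $j>N/2$. Hence
$$\int_0^1\kappa(\sigma)\,d\sigma\ \le\ 1+\beta\sum_{j=2}^{\lfloor N/2\rfloor}\frac1j.$$
Since $q-1-\log q\ge0$, taking the supremum in (15) gives
$$A\ \ge\ N-1+\beta\,\varepsilon(n,d).$$
If $\varepsilon(n,d)>0$, the right side is at least $N-1+\varepsilon(n,d)$. ∎

### Proof of Theorems A and B

Let $\gamma_0$ be either of the lower bounds for $\gamma$ in Theorem C. It depends only on $n$ and $d$. We claim that every $v=\operatorname{ord}_F$ on $X$ satisfies
$$A(v)\ \ge\ (n+1)\Bigl(1-\frac1{\gamma_0}\Bigr)S(v). \tag{16}$$

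Put $E=(n+1)S(v)-A(v)$. If $E\le0$, then (16) is clear. If $E>0$, let $I$ be the ideal generated by the forms of Proposition 3.1. It vanishes on the centre of $v$, so Theorem C applies.

Since $f\in I$, every zero of $I$ lies on $X$. Near such a point take analytic coordinates $(f,z)$ on $\mathbb P^{N-1}$. Then $I$ is the sum of $(f)$ and the ideal $I|_X$ in the variables $z$. By (Q3),
$$\operatorname{lct}(X,I|_X)=\gamma-1\ge\gamma_0-1.$$
Since $v(I|_X)\ge E$, we get $A(v)\ge(\gamma_0-1)E$. This is equivalent to (16).

By (Q1) and (16),
$$\delta(X)\ \ge\ \frac{n+1}{r}\Bigl(1-\frac1{\gamma_0}\Bigr).$$
Taking $\gamma_0=(n+2)/d$ gives Theorem B. Taking $\gamma_0=(n+1+\varepsilon)/q$ gives the inequality in Theorem A. That bound exceeds $1$ because $r<n+1$.

It remains to check the numerical assertions. Put $B=e^q/q$, so that $\log B=q-\log q$. Write $\mathsf h_m=\sum_{j\le m}1/j$. Assume $d\ge5$ and $n\le B$. We must show that $\mathsf h_{\lfloor n/2\rfloor+1}<\log B$.

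* If $d=5$, then $n\le13$, and $\mathsf h_7<2.60<4-\log4$.
* If $d\ge6$, then $B>29$ and $m:=\lfloor B/2\rfloor+1\ge15$. The sequence $\mathsf h_m-\log m$ is decreasing, and it is less than $0.611$ at $m=15$. So
$$\mathsf h_{\lfloor n/2\rfloor+1}\le\mathsf h_m<\log B-\log2+\frac2B+0.611<\log B.$$

Finally, suppose $d\ge5$ and $q\ge\log n+\log\log n+1$. The function $e^t/t$ is increasing for $t\ge1$, and $\log\log n+1\le\log n$. Hence
$$\frac{e^q}{q}\ \ge\ \frac{e\,n\log n}{2\log n}>n.$$
This completes the proof. ∎
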